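\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\underline b}
\newcommand{\ee}{\mathsf e}
\newcommand{\cc}{\mathsf c}
\newcommand{\Eret}{E_{\rm ret}}

\begin{document}
\title{Non-scattering finite-energy solutions to defocusing energy subcritical wave equation\footnote{MSC classes: 35L05, 35L71.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the wave equation $\partial_t^2u-\Delta u=-|u|^{p-1}u$ in dimensions $3\le d\le 6$, for every power strictly between the conformal and the energy critical ones. Its solutions are known to scatter if the energy of the data decays fast enough at infinity. We prove that finite energy alone does not imply scattering. The non-scattering data are dense in the energy space, may have a polynomially decaying energy, and may leave almost all their energy behind every light cone. Our examples are real-valued and non-radial. They contain a wave packet whose frequency is halved infinitely many times.
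\end{abstract}

\section{Introduction}

\subsection{Background}
Our topic is the long time behaviour of real-valued solutions to
\[
 \left\{\begin{array}{ll} \partial_t^2 u - \Delta u = - |u|^{p-1}u, & (x,t) \in \Rm^d \times \Rm; \\
 (u,u_t)|_{t=0} = (u_0,u_1). & \end{array}\right.\quad (CP1)
\]
Here $3\le d\le 6$, and $p$ lies between $p_c=1+4/(d-1)$ and $p_e=1+4/(d-2)$.

\paragraph{Energy} For $\Sigma\subset\Rm^d$ we write
\[
 E(t;\Sigma)=\int_\Sigma\Big(\frac12|\nabla u|^2+\frac12|u_t|^2+\frac{|u|^{p+1}}{p+1}\Big)dx.
\]
Data of finite energy $E=E(0;\Rm^d)$ give a global solution, and $E$ is conserved. The weighted energy $E_\kappa$ is the same integral at $t=0$ with the weight $1+|x|^\kappa$.

\paragraph{Scattering} We say that $u$ scatters if its distance in $\dot H^1\times L^2$ to some free wave tends to zero as $t\to+\infty$. Ginibre--Velo \cite{gvenergy} developed a scattering theory in the energy space for nonlinearities which behave slightly better than the power $p_e$ at both zero and infinity. For a pure power $p<p_e$ the known theorems require more than finite energy. One may assume that the data are radial and belong to the critical Sobolev space (Dodson \cite{dodson}, $d=3$), or that $E_\kappa<\infty$. The second approach goes back to the conformal conservation law \cite{gvconf}. The weight was lowered by Yang \cite{yang}, and then by Shen \cite{shen3d,shenhd} to
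\[
 \kappa>\frac{(d+2)(d+3)-(d+3)(d-2)p}{(d-1)(d+3)-(d+1)(d-3)p}.
\]

\paragraph{Retarded energy} The work closest to ours is Shen \cite{shen}, which extends \cite{shenenergy} from dimension $3$. It proves that a radial finite-energy solution with $p_c\le p<p_e$ approaches a free wave of energy $\tilde E\le E$ outside every forward light cone, that scattering is equivalent to $\tilde E=E$, and that this equality holds if $E_\kappa<\infty$ with $\kappa=\frac{4-(d-2)(p-1)}{p+1}$. Li--Shen \cite{lishen} treat some smaller powers. Shen \cite{shenext} proves exterior scattering without symmetry when $d\le5$ and $1+6/d<p<p_e$. In the radial case $E-\tilde E$ is the retarded energy
\[
 \Eret(u)\doteq\lim_{R\to+\infty}\ \lim_{t\to+\infty}E(t;B(0,t-R)).
\]
Both limits are monotone, so this quantity is defined without symmetry as well. It vanishes for a scattering solution, because it vanishes for free waves and $\liminf_{t\to\infty}\|u(t)\|_{L^{p+1}}=0$; see \cite[Section 2]{shen}. These works leave open whether the extra assumptions can be dropped, that is, whether every finite-energy solution scatters. We show that the answer is no for all $p_c<p<p_e$.

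\subsection{The main idea}
We prescribe the solution on the cone $t=|x|$, which amounts to sending in waves from far away. A wave packet of energy $1$ goes through infinitely many stages. In each stage its frequency is halved, and its length and its distance to the cone are roughly doubled. The waves needed in stage $n$ have exponentially small energy. There are three ingredients.

First, a rapidly oscillating incoming wave replaces $|u|^{p-1}u$ by an averaged nonlinearity. This one is smooth near zero and has a quadratic term that we may prescribe. Second, two resonant interactions carry out one stage, up to an error of arbitrarily high order. Third, these interactions amplify errors, so we cancel the amplification by a feedback. The feedback force is itself produced by weak incoming waves; no force remains in the equation.

Several ideas come from elsewhere. Smoothing by fast oscillation is called dither in control theory \cite{dither}. Phase matching by a periodic medium and the $\tanh$--$\mathrm{sech}$ solution are from nonlinear optics \cite{abdp}, and our expansions are of the type used in nonlinear geometric optics \cite{jmr}. Energy transfer in prescribed stages appears in \cite{ckstt,tao}, sources created by interacting waves in \cite{klu}, and feedback through low frequencies in \cite{at}.

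\subsection{Main Results}
\begin{theorem}[Failure of scattering]\label{main}
Assume $3\le d\le6$ and $p_c<p<p_e$. There is $\kappa=\kappa(d,p)>0$ with the following property. Let $u_0,u_1\in C_0^\infty(\Rm^d)$, $R_0>0$ and $0<E_*<E^*$. Then there are data $(\tilde u_0,\tilde u_1)$, supported in $|x|\ge R_0$, with
\[
 E(\tilde u_0,\tilde u_1)<E^*,\qquad E_\kappa(\tilde u_0,\tilde u_1)<\infty,
\]
so that the solution $u$ to (CP1) with data $(u_0+\tilde u_0,u_1+\tilde u_1)$ satisfies $\Eret(u)\ge E_*$. In particular $u$ does not scatter.
\end{theorem}

Taking $u_0=u_1=0$ and rescaling, or taking $E^*$ small, we obtain

\begin{corollary}
Let $d,p,\kappa$ be as above.
\begin{itemize}
\item[(a)] Given $E>0$ and $c<1$, there is a solution of energy $E$ with $E_\kappa<\infty$ and $\Eret\ge cE$.
\item[(b)] The data of non-scattering solutions are dense in $(\dot H^1\cap L^{p+1})\times L^2$.
\end{itemize}
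\end{corollary}

\begin{remark}
Thus the radial assumption and the weight in the scattering theorem of \cite{shen} cannot both be removed, even for small energy. Without symmetry, the infimum of the exponents $\kappa$ which guarantee scattering is positive, and the exterior scattering of \cite{shenext} does not extend to the whole space.
\end{remark}

\begin{remark}
The construction uses the angular directions in an essential way. We do not decide whether a radial solution can have $\tilde E<E$. Our $\kappa$ is very small, and the proof does not cover $p=p_c$.
\end{remark}

\subsection{Structure of this paper}
Section 2 introduces coordinates and parameters. The oscillating background is defined in Section 3, the approximate solution in Section 4 and the feedback in Section 5. Section 6 estimates the error, and Section 7 proves Theorem \ref{main}.

\section{Preliminary Results}

\subsection{Notations}
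We put $f(u)=|u|^{p-1}u$, $\langle z\rangle=(1+|z|^2)^{1/2}$ and
\[
 \gamma=\frac{(d-1)(p-1)}2-2>0,\qquad \beta=\frac{2\gamma}{p-1}\in(0,1).
\]
Our assumptions imply $p>9/5$ and $p\ne2,3$. The letter $\zeta$ denotes a smooth, radially nonincreasing cut-off which is $1$ on $|\cdot|\le1$ and $0$ on $|\cdot|\ge2$.

\subsection{Null coordinates and energy flux}
Write $x=(x',x_d)$ and $\tau=(t+x_d)/2$. The conformal transformation
\[
 \eta=\frac{t^2-|x|^2}{4\tau},\qquad\sigma=-\frac1\tau,\qquad z=\frac{x'}\tau,\qquad u=\tau^{-\frac{d-1}2}w
\]
maps $\{t>|x|\}$ onto the wedge $\{\eta>0,\ \sigma<0,\ z\in\Rm^{d-1}\}$. It turns (CP1) into
\begin{equation}\label{eqw}
 \Box w+|\sigma|^\gamma f(w)=0,\qquad\Box=\partial_\eta\partial_\sigma-\Delta .
\end{equation}
From now on $\nabla$ and $\Delta$ act on $z$. Let $\mathcal P[w]=\frac12|\nabla w|^2+|\sigma|^\gamma\frac{|w|^{p+1}}{p+1}$. Up to divergences in $z$, the multipliers $w_\eta$ and $w_\sigma$ give
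\begin{equation}\label{flux}
 \partial_\sigma\tfrac12w_\eta^2+\partial_\eta\mathcal P[w]=0,\qquad \partial_\sigma\mathcal P[w]+\partial_\eta\tfrac12w_\sigma^2\le0 .
\end{equation}
The face $\eta=0$ is the cone $t=|x|$, parametrized by $x=\tau(z,1-|z|^2/4)$. Where $|z|\le1$, the energy flux of $u$ through it is
\begin{equation}\label{coneflux}
 (1+O(|z|))\Big(\mathcal P[w]+\tfrac12\big(\sigma w_\sigma+\tfrac{d-1}2w\big)^2\Big)d\sigma\,dz .
\end{equation}
Since $w_\eta=\tau^{(d-1)/2}(u_t-u_{x_d})$, the energy flux of $u$ through a null hyperplane $\sigma=\mathrm{const}$ is at least $\frac12w_\eta^2\,d\eta\,dz$.

\subsection{Local theory}\label{sec:local}
Mixed norms $L^qL^r$ in the wedge refer to the time $\eta+\sigma$. For $p_c<p'<p_e$ put $\mathcal Y_{p'}=L^{2p'/((d-2)p'-d)}L^{2p'}$. The Strichartz estimates \cite{gvstr} bound $\|w\|_{\mathcal Y_{p'}}$ by the $\dot H^1\times L^2$ norm of the data plus $\|\Box w\|_{L^1L^2}$. The time exponent of $\mathcal Y_{p'}$ is larger than $p'$. Thus a contraction argument works on time intervals whose length is a negative power of the size of the data and of the coefficients; see \cite[Section 2.3]{shen}.

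We also prescribe data on two null faces $\eta=0$ and $\sigma=\mathrm{const}$. Two $H^1$ functions which agree on the corner are the traces of a free wave whose energy is controlled by their norms \cite{hormander}. Hence the same argument applies to this problem. By \eqref{flux} the solution of \eqref{eqw} exists as long as the boundary data are given. Its values up to a given $\sigma$ depend only on the boundary data up to that $\sigma$.

\subsection{Stages and parameters}
Let $1\ll k_1\ll k_2$ be constants and let $\delta>0$ be small. Define $\lambda,L,\varsigma,Z$ by
\[
 \lambda=2^{1+k_2\delta},\quad(\lambda L^{-\beta/2})^{\frac{p-1}2}=2^{\delta(pk_2-(p-3)k_1-20)},\quad\varsigma=\lambda/L,\quad Z=\sqrt{\lambda\varsigma}.
\]
As $\delta\to0$ we have $Z\to2^{1-1/\beta}<1$, so $2\varsigma<Z^2<1$. We choose $\delta$ so that $L$, a nonconstant continuous function of $\delta$, is irrational. Let $O$ permute the basis $e_1,\dots,e_{d-1}$ cyclically, with $Oe_1=e_2$, and put
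\[
 D(\eta,\sigma,z)=(\lambda\eta,\varsigma\sigma,ZOz),\qquad\eps=\eps_n=2^{-\delta n},\qquad\ell=\ell_n=2^{\delta'n}.
\]
Working \emph{in the coordinates of stage $n$} means replacing $w$ by $(Z^{d-1}/\lambda)^{n/2}w\circ D^n$. The coefficient $|\sigma|^\gamma$ then becomes $\Lambda|\sigma|^\gamma$, where $\Lambda=\eps^{20+(p-3)k_1-pk_2}$. Stage $n$ itself is the slab
\[
 \sigma\in I\doteq[-2,-2\varsigma].
\]
We use the stages $n\ge n_0$. In the original coordinates they begin at $\sigma_*=-2\varsigma^{n_0}$. The passage from the coordinates of stage $n$ to those of stage $n+1$ preserves $\int w_\eta^2\,d\eta dz$ and $\int\mathcal P\,d\sigma dz$. It multiplies $\int\mathcal P\,d\eta dz$ by $1/L$, and $\|\Box w\|_{L^2}^2$ by $\varsigma$.

Fix $-1<\sigma_1<\sigma_2<-2\varsigma$. The frequency $N=N_n\simeq\eps^{-k_2}$ is defined by
\[
 N_{n_0}=\eps_{n_0}^{-k_2},\qquad N'=N(1+\eps^4)/2,\qquad N_{n+1}=\lambda N_n'.
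\]

\paragraph{Order of choices} We shall use four more parameters $R\ll\Omega\ll T\ll\Theta$, all fixed powers of $1/\eps$. We choose $k_1$, $k_2$, these four exponents, a large integer $J$, $\delta$, a small $r$ and a large $r_0$, a small $\delta'$, and finally $n_0$, in this order. The exponent $C$ in a bound like $T^C$, $2^{C\delta}$ or $\ell^C$ is independent of $T$, $\delta$ or $\delta'$ respectively, and of all later choices. In particular $\ell^C$ is smaller than any power of $1/\eps$ that we meet. Implicit constants are independent of $n$ and $n_0$, and $o(1)$ tends to zero as $n_0\to\infty$, uniformly in $n\ge n_0$.

\section{The oscillating background}

\subsection{Definition}
Put $F_0(y)=\frac12\int_{-1}^1f(y+s)\,ds$. This function is odd, convex on $[0,\infty)$ and smooth on $(-1,1)$, and $F_0'(0)=1$. Choose smooth functions $\nu_1$ (odd) and $\nu_2$ (even), supported in $\frac12<|s|<1$, with $\int_0^1\nu_i=\int s\nu_1=0$, so that $F_i(y)=\int f(y+s)\nu_i(s)\,ds$ satisfy
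\[
 F_1(y)=y^2+O(y^4),\qquad F_2(y)=y+O(y^3).
\]
This is possible because $1,s,s^p,s^{p-2}$ are linearly independent, as are $1,s^{p-1}$. For small $\chi=(\chi_1,\chi_2)$ let $Q_\chi$ be the increasing diffeomorphism of $[-1,1]$ which sends the measure $ds/2$ to $(\frac12+\chi_1\nu_1+\chi_2\nu_2)ds$. It is smooth in $\chi$ and fixes $0$.

Next we choose a mass. In the coordinates of stage $n$, where masses are multiplied by $Z^n$, let
\[
 m_0^2=\eps^{20-2k_1-k_2}\max\{1,\eps^{80/(3-p)}\},\qquad-2\le\sigma\le\sigma_2 .
\]
We interpolate these values so that, in the original coordinates, $m_0(\sigma)$ is smooth and nondecreasing, and $m_0(\varsigma\sigma)=Z^{-\mathfrak a}m_0(\sigma)$ with $1<\mathfrak a\le1+C\delta$. Still in the original coordinates, put
\[
 m(\sigma,z)=\zeta(2z)^{\frac{p-1}2}\min{}^*\{m_0(\sigma),C_0|z|^{-\mathfrak a}\}.
\]
Here $C_0$ is large, and $\min^*$ is smooth, homogeneous of degree one, nondecreasing in both arguments, and equal to the minimum unless their ratio is in $[\frac12,2]$. Let $\mathfrak p(\sigma)$ be the power of $|\sigma|$ which equals $\eps_n^{40}$ at $\sigma=-\varsigma^n$. Define amplitudes $b_0,b_1$ by
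\[
 b_1=\rho b_0,\qquad\rho=\mathfrak p^{1/(3-p)},\qquad|\sigma|^\gamma b_0^{p-1}(1-\mathfrak p+\rho^2)=m^2,
\]
and let $\ub,\bar b$ be their minimum and maximum. With $\mathrm{tri}(\theta)=\frac2\pi\arcsin\sin2\pi\theta$, define a $1$-periodic function of $\theta$ by
\[
 \mathsf h(\sigma,z,\theta)=\begin{cases}b_0\,\mathrm{tri}\big(\theta/(1-\mathfrak p)\big),&0\le\theta\le1-\mathfrak p;\\ b_1\,Q_{\chi(\sigma,z)}\big(\mathrm{tri}((1-\theta)/\mathfrak p)\big),&1-\mathfrak p\le\theta\le1.\end{cases}
\]
It is Lipschitz and has mean zero. The background is
\[
 h(\sigma,z)=\mathsf h(\sigma,z,\theta(\sigma)),\qquad\theta(\sigma)=|\sigma|^{-\frac{1-\beta}4}-|\sigma_*|^{-\frac{1-\beta}4}.
\]
The functions $\chi_1,\chi_2$ will be chosen in Sections 4 and 5. In each stage their supports and $C^3$ norms will be bounded by a power of $\Theta$, and
\begin{equation}\label{chi}
 |\chi_i|+|\partial_\sigma\chi_i|=o(1),\qquad\int\sup_{\sigma\in I}\mathfrak p\,b_1^2|\nabla\chi_i|^2dz\le\eps .
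\end{equation}
The short second part of the period is there to gain the factor $\mathfrak p$ in this integral.

The averaged nonlinearity $F(w)=|\sigma|^\gamma\int_0^1f(w+\mathsf h)\,d\theta$ depends on $(\sigma,z)$ but not on $\eta$. Where $m>0$, with $\cc=|\sigma|^\gamma b_0^{p-3}$, we have
\[
 F(w)=\cc\big[(1-\mathfrak p)b_0^3F_0(w/b_0)+b_1^3(F_0+\chi_1F_1+\chi_2F_2)(w/b_1)\big].
\]
We write $F=F^0+\chi_2H$, where $H=\cc b_1^3F_2(w/b_1)$, and $G(w)=\int_0^wF$. For $|w|<\ub/2$ these functions are smooth in $w$, and
\[
 F^0(w)=m^2w+\Gamma w^2+O(\cc|w|^3),\qquad\Gamma=\cc b_1\chi_1 .
\]

\subsection{Basic estimates}
In the coordinates of stage $n$ we have $m=m_0$ for $\sigma\in I$ and $z$ in a ball whose radius is as large as we wish, by the choice of $C_0$. There
\[
 b_0\simeq\eps^{-k_1}N^{-1},\qquad\cc\simeq\eps^{20}N^3,\qquad\eps^{-k_1}\le m_0^2/N\le\eps^{-3k_1}.
\]
For $|z|\gg1$ and $\sigma\ge-2$ the mass $m$ is independent of $\sigma$. Since $\gamma>0$ and $\delta$ is small, $b_0$ and $b_1$ are nondecreasing in $\sigma$. Suppose that $|z|\le Z^{-n/2}$, $\sigma\ge-2$, and either $\sigma\in I$ or $|z|\gg1$. Then $m\simeq m_0(-1)\langle z\rangle^{-\mathfrak a}$, and $p>9/5$ gives
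\begin{equation}\label{tails}
 \ub\gtrsim\eps^{-k_1/2}N^{-1}\langle z\rangle^{-3},\qquad\cc\lesssim\eps^{20}N^3\langle z\rangle^4,\qquad\cc\bar b\lesssim N^3\langle z\rangle^{3/5}.
\end{equation}
The logarithms of $m,b_0,b_1,\cc$ have bounded derivatives there with respect to $\sigma\partial_\sigma$ and $\nabla$. For $\sigma\in I$ and all $z$,
\begin{equation}\label{bdecay}
 b_i+\langle z\rangle|\nabla b_i|\lesssim\eps^{-2k_1}N^{-1}\langle z\rangle^{-\frac2{p-1}},\qquad G(w)\simeq m^2w^2+\Lambda|w|^{p+1}.
\end{equation}

\begin{lemma}\label{lem:G}
For $\sigma\in I$ we have $\partial_\sigma G\le(\partial_\sigma\log m_0^2+C\delta+o(1))G$. Let $|Y|=o(\ub)$, and write $\Phi^Y(\phi)=\Phi(Y+\phi)-\Phi(Y)-\Phi_w(Y)\phi$. Then
\[
 |G^Y-G|+|(\partial_\sigma G)^Y-\partial_\sigma G|=o(1)G,\qquad|F^Y|\lesssim G/\ub .
\]
\end{lemma}
\begin{proof}
We may assume $m>0$. Let $G_i(y)=\int_0^yF_i$. If $\chi=0$, then $G$ is a combination of the functions $b_i^2G_0(w/b_i)$ with coefficients $m^2\frac{1-\mathfrak p}{1-\mathfrak p+\rho^2}$ and $m^2\frac{\rho^2}{1-\mathfrak p+\rho^2}$. These functions decrease as $b_i$ increases, by convexity of $F_0$. The logarithmic derivatives of the coefficients are at most $\partial_\sigma\log m_0^2+C\delta$. By \eqref{chi}, the terms with $\chi$ contribute $o(1)G$.

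For the other claims use $G_0(y)\simeq y^2\langle y\rangle^{p-1}$ and Taylor's formula. If $\Phi$ is $G_i$ or $yG_i'$, then $|\Phi''(y+s)-\Phi''(y)|=o(1)\langle y\rangle^{p-1}$ as $s\to0$. Also $|F_i''(y)|\lesssim\langle y\rangle^{p-1}$.
\end{proof}

\begin{lemma}\label{lem:hflux}
The flux \eqref{coneflux} of $h$ during stage $n$ is $O(\eps_n)$.
\end{lemma}
\begin{proof}
We have $\int\mathcal P[h]\,d\sigma dz\lesssim\eps+\eps^{k_2-Ck_1}$ by \eqref{chi}, \eqref{bdecay} and $2\frac{p+1}{p-1}>d-1$. In the original coordinates
\[
 \sigma^2h_\sigma^2+h^2\lesssim|\sigma|^{-\frac{1-\beta}2-\beta-C\delta}|z|^{-\frac{4\mathfrak a}{p-1}}1_{|z|\le1}.
\]
Since $4/(p-1)<d-1$, the integral of this over stage $n$ is $O(\varsigma^{n(1-\beta)/4})$.
\end{proof}

\section{The approximate solution}

\begin{proposition}\label{prop:U}
There are $\chi_1$ satisfying \eqref{chi} and a function $U$ on $\{\eta\ge0,\ \sigma_*\le\sigma<0\}$, vanishing near $\sigma_*$, with the following properties in the coordinates of each stage $n$.
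\begin{itemize}
\item[(a)] $\Box U+F^0(U)=\sum_j\mathsf E_j^U$, where $\mathsf E^U_n$ is supported in $\sigma\ge-2$ and $\|\mathsf E^U_n\|_{L^2}\le\eps^J$.
\item[(b)] There is $R=\eps^{-C}$, with $C$ independent of $J$ and $\delta$, so that for $\sigma\in I$
\begin{gather*}
 |U|=o(\ub),\qquad|\partial_{\sigma,z}^\iota U|\lesssim R^{|\iota|}\ub\quad(|\iota|\le J),\qquad U=0\quad(\eta\ge R),\\
 |U_\sigma|=o(\ub)\quad(|z|\ge R),\qquad|U_\eta|\le R^C\quad(|z|\le5R).
\end{gather*}
At later times $U=0$ where both $\eta\ge R$ and $|z|\ge R$.
\item[(c)] The flux \eqref{coneflux} of $U|_{\eta=0}$ during stage $n$ is $1+o(1)$ if $n=n_0$, and $O(1/\ell)$ if $n>n_0$.
\item[(d)] For $\sigma=\sigma_2$ and bounded $z$ we have $N'U=2\mathcal E\cos\psi_3+O(\eps\ell^C)$. Here $\partial_\eta\psi_3=N'$. The function $\mathcal E$ is supported in a fixed compact subset of $\{\eta>0\}$, has derivatives $O(\ell^C)$, and $\int\mathcal E^2d\eta dz=1+O(1/\ell)$.
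\end{itemize}
\end{proposition}

The proof occupies this section. In each stage the packet first meets a cheap wave, the pump, which changes its direction and shape. Then its frequency is halved.

\subsection{Rays and phases}
The incoming and outgoing directions are the null vectors
\[
 V=(1,1,-2e_1),\qquad V'=(L,1,-2\sqrt Le_2)=\varsigma^{-1}DV,
\]
which we also regard as derivatives. The packet turns at the point $P$ defined by $DP-P=(1-\varsigma)V'$. This point has $\sigma=-1$ and $\eta=(1-\varsigma)L/(\lambda-1)$. The outgoing line $P+\Rm V'$ enters the wedge at $\sigma=-1-\frac{1-\varsigma}{\lambda-1}>-2$, and it is the incoming line of the next stage.

The eigenvalues of $D$ are distinct and $V'$ has a component along each eigenvector. So any $d+1$ consecutive vectors $D^jV'$ form a basis. Let $s_0$ be the affine function which vanishes at $P$, is constant along $V',\dots,D^{d-1}V'$, and has $Vs_0=1$. Put $s_j=s_0\circ D^j$. Then $s_0,\dots,s_d$ are coordinates centred at $P$, since their matrix on $D^{-1}V',\dots,D^{-d-1}V'$ is triangular with nonzero diagonal. The functions $s_1,\dots,s_d$ are constant along $V$, and $s_0,\dots,s_{d-1}$ are constant along $V'$.

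For a phase $\psi$ with $\Box\psi=0$ we have
\begin{equation}\label{wkb}
 e^{-i\psi}(\Box+m_0^2)(ae^{i\psi})=\mathsf p(\psi)a+i(\psi_\sigma\partial_\eta+\psi_\eta\partial_\sigma-2\nabla\psi\cdot\nabla)a+\Box a,
\end{equation}
where $\mathsf p(\psi)=|\nabla\psi|^2-\psi_\eta\psi_\sigma+m_0^2$. We use four phases with $\mathsf p=0$:
\begin{align*}
 \psi_1&=N(\eta+z_1+\sigma)+N^{-1}\textstyle\int m_0^2\,d\sigma,&\psi_2&=2\psi_3+\xi_2\cdot z,\\
 \psi_3&=N'(\eta+\sqrt Lz_2+L\sigma)+N'^{-1}\textstyle\int m_0^2\,d\sigma,&\psi_4&=\psi_2-\psi_1-\xi_1\cdot z .
\end{align*}
The phase $\psi_3$ continues as $\psi_1$ in the next stage. The phases $\psi_2,\psi_4$ are used here only for $\sigma\le\sigma_2$, where $m_0$ is constant. The vector $\xi_2\in\mathrm{span}(e_1,e_2)$ is the small solution of
\[
 2\nabla\psi_1\cdot\xi_2=m_0^2,\qquad4\nabla\psi_3\cdot\xi_2+|\xi_2|^2=3m_0^2 .
\]
Both its components are positive and $\simeq m_0^2/N$. We have $\partial_\eta\psi_4=N\eps^4$ and $\partial_\sigma\psi_4=N(L-1)+O(N\eps^4)$. We choose $\xi_1=O(N)$ so that $\mathsf p(\psi_4)=0$ and $\nabla\psi_4$ is a positive multiple of $\mathbf e=(e_1+e_2)/\sqrt2$. Then $|\nabla\psi_4|\simeq N\eps^2$. Put
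\[
 M=\frac{\partial_\sigma\psi_4}{2|\nabla\psi_4|}\simeq\eps^{-2},\qquad y=M\mathbf e\cdot z .
\]
The rays of the pump phase $\psi_4$ have direction $(1,O(\eps^4),-\mathbf e/M)$, so $y+\eta$ is constant on them.

\begin{lemma}\label{lem:div}
A fixed integer combination $\psi$ of $\psi_1,\dots,\psi_4$, other than $\pm\psi_i$, satisfies $|\mathsf p(\psi)|\gtrsim\eps^2m_0^2$. We call such phases non-resonant.
\end{lemma}
\begin{proof}
Write $\psi=j_1\psi_1+j_3\psi_3+j_4\psi_4+l\,\xi_2\cdot z$. Then
\[
 \mathsf p(\psi)=-\tfrac12N^2\big[j_1j_3(L+1)+j_4(2j_1+j_3)(L-1)\big]+O(N^2\eps^2).
\]
As $L$ is irrational, the bracket vanishes only if two of the $j_i$ are zero. Call the remaining one $j$. Then $\mathsf p(\psi)=m_0^2(1-j^2+c\,jl+o(\eps^2))$, where $c=1$, $c=\frac32$ or $c\simeq\eps^2$ in the three cases. The expression $1-j^2+cjl$ vanishes only for $(j,l)=(\pm1,0)$ and, when $c=\frac32$, for $(j,l)=\pm(2,1)$. Otherwise it is $\gtrsim\eps^2$ in absolute value.
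\end{proof}

\subsection{The leading term}
Let $K(y)=\sum_{l\in\mathbb Z}\langle l\rangle^{-r_0}e^{ily}$. We take
\begin{align*}
 \Gamma&=2\,\mathrm{Re}\big[\tfrac12\eps N^2\gamma_1K(y)e^{i\xi_1\cdot z}+iN'^2\gamma_2e^{i\xi_2\cdot z}\big],\\
 U^0&=2\,\mathrm{Re}\Big[\frac{a_1}Ne^{i\psi_1}+\frac{a_2}{2N'}e^{i\psi_2}+\frac{a_3}{N'}e^{i\psi_3}-\frac{iq}{\eps N}e^{i\psi_4}\Big].
\end{align*}
Here $\gamma_1,\gamma_2\ge0$ are functions of $(\sigma,z)$ with supports of diameter $O(r)$. The first equals $1$ near the projection of the box $\{|s_j|\le r\}$. The second is located at the point $\sigma=\sigma_1$ of the outgoing line and has size $O(\log\ell)$. Since $|\Gamma|+|\Gamma_\sigma|\lesssim\ell N^2$ and $|\nabla\Gamma|\lesssim\eps N^3$, the function $\chi_1=\Gamma/(\cc b_1)$ satisfies \eqref{chi}.

Collect the coefficients of $e^{i\psi_1},e^{i\psi_2},e^{i\psi_3}$ in $(\Box+m_0^2)U^0+\Gamma(U^0)^2$ and average in $y$. To leading order they vanish if
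\begin{equation}\label{system}
 Va_1=-\bar\mu a_2,\qquad V'a_2=\mu a_1-\gamma_2a_3^2,\qquad V'a_3=\gamma_2a_2\bar a_3,
\end{equation}
where $\mu$ is the $y$-average of $\gamma_1Kq$. We can prescribe this coupling. Given a smooth $\mu$ supported in the box, expand it as $\sum\mu_l(\sigma,z)e^{il\eta}$ and put
\[
 q[\mu]=\sum_l\langle l\rangle^{r_0}\mu_l(\sigma',z')e^{il(y+\eta)},
\]
where $(0,\sigma',z')$ is the foot of the pump ray through the given point. Then $q[\mu]$ is constant on pump rays. Near $P$, the $y$-average of $\gamma_1Kq[\mu]$ is $\mu+O(\eps^2\|\mu\|_{C^1})$.

\paragraph{Envelopes} Let $0\le\varphi_n\le1$ be equal to $1$ for $|s|\le1-\ell_n^{-4}$ and supported in $|s|<1-\ell_{n+1}^{-4}$, with derivatives $O(\ell^C)$. Let $S$ and $S'$ be the $d\eta dz$ volumes of the sections of the tubes $\{|s_1|,\dots,|s_d|\le r\}$ and $\{|s_0|,\dots,|s_{d-1}|\le r\}$. Computing the volume of the box in two ways gives $S'=S|V's_d|$. Put
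\[
 \mathcal E^{\rm in}=\frac{1-1/\ell_{n-1}}{\sqrt S}\prod_{j=1}^d\varphi_{n-1}(s_j/r),\qquad
 \mathcal E=\frac{1-1/\ell_n}{\sqrt{S'}}\prod_{j=0}^{d-1}\varphi_n(s_j/r).
\]
The envelope $\mathcal E$ becomes $\mathcal E^{\rm in}$ in the next stage. In stage $n_0$ we take instead $\mathcal E^{\rm in}=0$ and $\gamma_1=0$.

Let $\gamma_2$ depend only on $\sigma$ in the outgoing tube, with $\int\gamma_2\,d\sigma=2\sqrt{S'}\log\ell$, and put $\tilde\gamma=\int_\sigma^0\gamma_2$. Let $g_0(s)=c\int_s^1\varphi_{n-1}(s')(1-s')^{-1/2}ds'$, normalized by $g_0(-1)=1$. We define
\begin{gather*}
 a_1=\mathcal E^{\rm in}g_0(s_0/r),\qquad a_3=\mathcal E\,\mathrm{sech}(\tilde\gamma\mathcal E),\qquad\mu=-Va_1/a_2,\qquad q=q[\mu],\\
 a_2=\Big(\mathcal E^2\tanh^2(\tilde\gamma\mathcal E)+\int_0^\infty(Va_1^2)(\cdot+sV')\,ds\Big)^{1/2}.
\end{gather*}
These functions solve \eqref{system}, provided $a_2>0$ on the rays which meet the support of $Va_1$, up to the time when they leave the box. To check this, note that $|(g_0^2)'|\le4c^2\le\frac12+C\ell^{-2}$. So the integral in $a_2$ is at most $(1-1/\ell_{n-1})^2(1+C\ell^{-2})/S'$ in absolute value. On the rays in question $\mathcal E^2=(1-1/\ell_n)^2/S'$ and $\tanh(\tilde\gamma\mathcal E)=1-O(\ell^{-3})$. Hence $a_2^2\gtrsim1/\ell$ there. All the amplitudes are therefore smooth, with derivatives $O(\ell^C)$.

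By \eqref{system} we have $Va_1^2+V'(a_2^2+a_3^2)=0$. Thus
\begin{equation}\label{seed}
 L\int_{\eta=0}(a_2^2+a_3^2)\,d\sigma dz=\int\mathcal E^2d\eta dz-\int(\mathcal E^{\rm in})^2d\eta dz .
\end{equation}
This is $1+O(1/\ell)$ in the first stage and $O(1/\ell)$ in the others.

\subsection{Corrections}
We first work in $\eta\le2M$, where $m=m_0$ near all our rays. Since $|U|\le\eps\ub$, we may replace $F^0$ by a Taylor polynomial of high degree. Our functions are then finite sums of terms $c(\eta,\sigma,z,y)e^{i\psi}$, with $c$ periodic in $y$ and $\psi$ an integer combination of the four phases. The coefficients are smooth in $(\eta,\sigma,z)$ with values in $C^k_y$. Each round below lowers $k$ by a bounded amount, so $k$ stays as large as needed if $r_0$ is large. In this subsection $O(\eps^j)$ means that a coefficient and its derivatives are $\lesssim\ell^C\eps^j$.

The following support properties will be preserved. Everything lies within $O(r)$ of three rays: the incoming ray up to $P$, the outgoing line, and the pump ray through $P$. Away from $P$, the first carries only multiples of $\psi_1$. The second carries only combinations of $\psi_2,\psi_3$, and only multiples of $\psi_3$ after the support of $\gamma_2$. The third carries only combinations of $\psi_4$ and $\xi_1\cdot z$, and only odd multiples of $\psi_4$ outside the support of $\gamma_1$. The constant in $O(r)$ grows with each round, which is why $r$ is chosen after $J$.

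We prove by induction, in all stages at once, that $U$ can be chosen so that the residual $\Box U+F^0(U)$ has the following property for $\eta\ge-r/j$.
\begin{itemize}
\item[$(\mathrm P_j)$] The non-resonant coefficients are $O(\eps^{j-3})$. The coefficients of $e^{i\psi_1},e^{i\psi_2},e^{i\psi_3}$ are $O(\eps^{j-1})$, and their $y$-averages are $O(\eps^j)$. The coefficient of $e^{i\psi_4}$ is $O(\eps^j)$.
\end{itemize}
The function $U^0$ satisfies $(\mathrm P_1)$. Indeed the terms of degree at least three are $O(\cc\eps^{-3}N^{-3})=O(\eps^{17})$. The terms $\Box a$ in \eqref{wkb}, and the differences between the exact ray directions and $V,V'$, carry a factor $\eps^{-Ck_1}/N$. The quadratic terms are $O(\eps^{-1})$. The resonant ones are those of \eqref{system}, together with $\eps\gamma_1Ka_2\bar a_1N/(2N')$ in the coefficient of $e^{i\psi_4}$. Now assume $(\mathrm P_j)$ and make four corrections.

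\paragraph{Non-resonant terms} Divide each non-resonant coefficient by $-\mathsf p(\psi)$ and add the result to $U$. By Lemma \ref{lem:div} the correction is $O(\eps^{j-5}m_0^{-2})$. The transport and nonlinear terms multiply it by at most $N\eps^{-2}$. So the new errors are $O(\eps^{j-7}N/m_0^2)=O(\eps^{j+1})$.

\paragraph{Oscillation in $y$} We have $|Vy|\simeq|V'y|\simeq\eps^{-2}$. Integration in $y$ therefore removes the mean-zero parts of the first three resonant coefficients by changing $a_1,a_2,a_3$ by $O(\eps^{j+1})$. The new errors are $O(\eps^{j+1})$.

\paragraph{The pump} Cut off the coefficient of $e^{i\psi_4}$ between $\eta=-r/j$ and $\eta=-r/(j+1)$, and integrate it forward along the pump rays. Because of the normalization of $q$, this changes $q$ by $O(\eps^{j+1}\langle\eta\rangle)$. The other waves meet the pump only at bounded $\eta$. So the new resonant errors are $O(\eps^{j+1})$, and the non-resonant ones are $O(\eps^{j-2})$.

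\paragraph{The averages} It remains to solve the linearization of \eqref{system}, with sources $R_i=O(\eps^j)$, for corrections $\dot a_1,\dot a_2,\dot a_3,\dot\mu$. We choose $\dot\mu=-\mu\,\overline{\dot a_2}/a_2$ and add $q[\dot\mu]$ to $q$. The system becomes
\begin{align*}
 V\dot a_1&=R_1,\\
 V'\dot a_2&=\mu\dot a_1-(\mu a_1/a_2)\overline{\dot a_2}-2\gamma_2a_3\dot a_3+R_2,\\
 V'\dot a_3&=\gamma_2(a_3\dot a_2+a_2\overline{\dot a_3})+R_3 .
\end{align*}
The first equation is now decoupled, which prevents errors from accumulating over the stages. We solve it backward, starting from zero after $P$, in every stage. Then we solve the other two backward from the end of the stage, where $\dot a_2=0$ and $\dot a_3$ is given by $\dot a_1$ of the next stage. On the support of $\mu$ we have $\mu a_1/a_2=V'\log a_2\ge0$. So the coefficients of $\dot a_2,\dot a_3$ have integral $O(\log\ell)$ along each ray. Gronwall's inequality, applied also to derivatives, gives $\dot a_i,\dot\mu=O(\eps^j)$.

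Near the incoming and outgoing rays the current amplitudes differ from the leading ones by $O(\eps)$. Hence the averages left over are $O(\eps^{j+1})$, and so is the new coefficient of $e^{i\psi_4}$. The new mean-zero parts are $O(\eps^j)$ and the new non-resonant terms are $O(\eps^{j-1})$. This proves $(\mathrm P_{j+1})$. We stop at $j=J+10$.

\subsection{The pump after the interaction}
For $M\le\eta\le2M$ we have $\Gamma=0$ on the support of $U$, and only odd multiples of $\psi_4$ occur. Multiply $U$ by $\zeta(\eta/M)$. This creates a residual of size $\ell^C\eps$, which we remove up to $\sigma=0$ as follows.

Use the null phase $\tilde\psi=\psi_4-m_0(-1)^2\sigma/(N\eps^4)$, and let $X=\partial_\sigma+\cdots$ be its ray direction. A term $R_je^{ij\tilde\psi}$ of the residual, with $j$ odd, is removed by adding $ce^{ij\tilde\psi}$, where $c$ is the forward solution of
\[
 (ijN\eps^4X+m^2)c=-R_j .
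\]
Since $m^2$ is real, $|c|\lesssim(N\eps^4)^{-1}\sup|R_j|$. Differentiating the equation shows that each derivative $\sigma\partial_\sigma,\partial_\eta,\nabla$ of the amplitudes costs at most $\eps^{-Ck_1}$. The equation gives the same cost for one additional $\partial_\sigma$. The wave has size at most $\ell^C\eps^{-3}/N$ and lies in $|z|\lesssim\eps^{-2}$. By \eqref{tails} each round multiplies the residual by at most
\[
 \ell^C(N\eps^4)^{-1}\big(\eps^{-Ck_1}+\eps^{12}N^3\cdot\eps^{-6}N^{-2}\big)\le\eps .
\]
Finitely many rounds reduce it to $\eps^{J+5}$.

We have used that the pump meets nothing else. At times $\sigma\ge-1+Cr$ it satisfies $|z|\simeq\eps^{-2}$ and $\eta/|z|=(1+o(1))M$. In the coordinates of a later stage $n$, the pump of stage $j$ thus has
\begin{equation}\label{oldpump}
 |z|\simeq\eps_j^{-2}Z^{j-n},\qquad\eta/|z|=(1+o(1))M_j(Z/\lambda)^{n-j}<M_n/2 .
\end{equation}
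So it avoids all waves of stage $n$ and the support of $\Gamma$.

This proves (a), and (d) holds by construction. For (c), the main part of $\int\frac12|\nabla U|^2d\sigma dz$ on $\eta=0$ is \eqref{seed}. The pump and the corrections have gradient $O(\eps\ell^C)$ there, and the potential term is smaller than that of $h$. The remaining term of \eqref{coneflux} acquires the factor $Z^{2n}$ on return to the original coordinates.

In (b) only the last two estimates need comment, and only for the old pumps. The pump of stage $j$ satisfies $|U_\sigma|\le\varsigma^{n-j}\eps_j^{-C}\ub$ and $|U_\eta|\le\lambda^{n-j}\eps_j^{-C}\ub$. By \eqref{oldpump}, $|z|\ge R$ implies $\varsigma^{n-j}\le Z^{n-j}\lesssim\eps^{-2}/R$, while $|z|\le5R$ implies $\lambda^{n-j}\le R^C$. Proposition \ref{prop:U} is proved.

\section{Feedback by incoming waves}

Write $\Theta=T^A$ with $A$ large, and put
\[
 \ee=\ee_n=\Theta^{-21},\qquad\alpha=\frac1{4A},\qquad\|\mathsf E\|_*^2=\iint_{\eta>0,\ -2<\sigma<0}(1+\eta)^{\alpha-1}\mathsf E^2 .
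\]
We take $J$ so large that $\eps^J=o(\ee)$.

\subsection{Producing a small force}
We call a real function $g$ \emph{admissible} in stage $n$ if $|\partial^\iota g|\lesssim_\iota\Omega^{30(1+|\iota|)}\ee$ and $g$ is supported in
\[
 0\le\eta\le2R,\qquad|z|\le3R,\qquad\sigma\in I,\quad\mathrm{dist}(\sigma,\partial I)\ge2/\Omega .
\]
Let $\zeta_2(\sigma,z)$ be $1$ on this set and supported where $|z|\le4R$, $\sigma\in I$ and $\mathrm{dist}(\sigma,\partial I)\ge1/\Omega$. With the null phase $\vartheta=\eta+\Theta z_1+\Theta^2\sigma$ we define
\[
 \chi_2=\Theta^{-10}\zeta_2\sum_{\omega\in\mathcal W}e^{i\omega(\vartheta-\eta)},\qquad\mathcal W=\{j/T:\ j\in\mathbb Z,\ 1\le|j|\le T^2\}.
\]
This function satisfies \eqref{chi} and is independent of $g$. The background is now fixed.

\begin{proposition}\label{prop:v}
For each admissible $g$ there is a real function $v$ so that
\[
 \big\|\Box v+F^0(U+v)-F^0(U)+\chi_2H(U+v)+g\big\|_*=o(\ee),
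\]
where $\chi_2$ is that of stage $n$ only. It satisfies $|v|+|\partial v|\le\Theta^{-8}$, and its values up to a given $\sigma$ depend only on $g$ up to that $\sigma$. It vanishes near $\sigma=-2$ and is supported in
\[
 \mathcal T_n=\{|z+2\eta e_1/\Theta|\le2\sqrt\Theta,\quad-2\le\sigma-\eta/\Theta^2\le-2\varsigma-1/\Omega\}.
\]
\end{proposition}
\begin{proof}
\emph{The linear problem.} Put $\mathcal V=F_w^0(U)$, $s=\eta/\Theta^2$, $\sigma'=\sigma-s$ and $z'=z+2\Theta se_1$. For $\omega\in T^{-1}\mathbb Z\setminus\{0\}$ the equation $(\Box+\mathcal V)(ae^{i\omega\vartheta})=\mathsf Se^{i\omega\vartheta}$ reads
\begin{equation}\label{schr}
 i\omega a_s-\Delta a+\mathcal Va=\mathsf S-\partial_{\sigma'}\big(\Theta^{-2}(a_s-a_{\sigma'})+2\Theta^{-1}\partial_{z_1'}a\big).
\end{equation}
On $\mathcal T_n$, even with its radius doubled, $|\partial^\iota_{\sigma,z}\mathcal V|\lesssim T^{1+|\iota|}$. For $\sigma\in I$ this follows from Proposition \ref{prop:U}(b). At later times the tube has $\eta,|z|\gtrsim\Theta/\Omega$, so that $U=0$ and $\mathcal V=m^2$ is independent of $\sigma$. We cut $\mathcal V$ off in $z'$ outside $\mathcal T_n$ and use the norms
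\[
 \|a\|_k=\sum_{|\iota|+l\le k}T^{-3|\iota|-5l}\sup_{\sigma'}\|\langle z'\rangle^l\partial^\iota_{\sigma',z'}a\|_{L^2_{z'}} .
\]
Without its last term, \eqref{schr} is a Schr\"odinger equation with a real potential and the parameter $\sigma'$. Since $|\omega|\ge1/T$, the commutators with $\langle z'\rangle^l\partial^\iota$ are bounded in these norms. As $s\le2$, the $L^2$ estimate gives $\|a(s)\|_k\lesssim\|a(0)\|_k+T\int_0^s\|\mathsf S\|_k$. The omitted term is then smaller than the data by a factor $T^C/\Theta$, in $L^1_s$ and in $L_s^\infty$, with a loss of three derivatives.

We iterate a fixed number of times and multiply by $\zeta(z'/\sqrt\Theta)$. The weights make the cut-off error negligible. In this way we solve \eqref{schr} up to a relative error $\Theta^{-40}$, linearly and causally, with support in $\mathcal T_n$. With a fixed loss of derivatives,
\begin{equation}\label{schrest}
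 \|a(s)-a(0)\|\le T^C\Big(s\|a(0)\|+\int_0^s\|\mathsf S\|\Big).
\end{equation}

\emph{The wave that carries $g$.} For $\sigma\in I$ and $|z|\le4R$ we have $R^{-C}\le H_w(U)\le R^C$. Expand $\tilde g=-g/H_w(U)$ in a Fourier series in $\eta$ of period $2\pi T$, and let $\tilde g_T=\sum_{\omega\in\mathcal W}\tilde g_\omega(\sigma,z)e^{i\omega\eta}$. Let $v^1=\sum_{\mathcal W}a_\omega e^{i\omega\vartheta}$ solve the linear problem with $\mathsf S=0$ and $a_\omega(0)=\Theta^{10}\tilde g_\omega$. Its size is at most $T^C\Theta^{-11}$.

In $\chi_2H_w(U)v^1$, the products of opposite frequencies add up to
\[
 \Theta^{-10}\zeta_2H_w(U)\sum a_\omega e^{i\omega\eta}=\zeta_2H_w(U)\,\tilde g_T(\eta,\sigma',z')+O(T^C\Theta^{-1/2}\ee).
\]
Here we used \eqref{schrest} and the fact that $s\lesssim\Theta^{-1/2}$ on $\mathcal T_n\cap\mathrm{supp}\,\zeta_2$. We claim that the main term is $-g$ up to $o(\ee)$ in $\|\cdot\|_*$. On the first period $(\sigma',z')=(\sigma,z)+O(T/\Theta)$, and the omitted Fourier modes, including the zero mode, have squared $L^2$ norm at most $\Omega^C\ee^2/T$. The other periods contribute to $\|\cdot\|_*^2$ at most
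\[
 \Omega^C\ee^2\sum_{1\le j\le\Theta^2/T}(jT)^{\alpha-1}\lesssim\Omega^C\ee^2\,\Theta^{2\alpha}/T=\Omega^CT^{-1/2}\ee^2 .
\]
This proves the claim.

\emph{The other terms.} The rest of $\chi_2H_w(U)v^1$, and the term $\chi_2H(U)$, are sums of at most $T^C$ sources $\mathsf Se^{i\omega\vartheta}$ with $\omega\ne0$. Those of the first kind have size $T^C\ee$. Those of the second kind have size $T^C\Theta^{-10}$ and are supported in $s\le R/\Theta^2$. By \eqref{schrest} they are all cancelled by a wave $v^2$ of size $T^C\Theta^{-12}$. Put $v=v^1+v^2$.

What remains is $\chi_2H_w(U)v^2=O(T^C\Theta^{-22})$ and the Taylor remainder, which is $O(\cc\bar b\,v^2)=O(T^C\Theta^{3/5-22})$ by \eqref{tails}. These bounds hold in $L^\infty_\eta L^2_{\sigma,z}$. Passing to $\|\cdot\|_*$ costs a factor $O(\Theta^\alpha)$, so the result is $o(\ee)$.
\end{proof}

The tubes $\mathcal T_n$ are pairwise disjoint. Indeed, in the coordinates of stage $n$ and for $\sigma\ge-2$, an earlier tube lies in $|z|\ge\Theta^{3/4}$, $\eta/|z|\le\Theta/3$. The part of $\mathcal T_n$ with $|z|\ge\Theta^{3/4}$ has $\eta/|z|=(\frac12+o(1))\Theta$. Earlier tubes also avoid the support of the current $\chi_2$.

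Given admissible $g_n$ for all $n$, put $Y=U+\sum v_n$. The errors of Propositions \ref{prop:U} and \ref{prop:v} then simply add up. Each change of stage multiplies $\|\cdot\|_*^2$ by at most $\lambda\varsigma=Z^2$, while $\ee_n/\ee_{n+1}=2^{C\delta}$. Summing a geometric series, we find on each slab $\sigma\in I$
\begin{equation}\label{eqY}
 \Box Y+F(Y)=-g_n+\mathsf E,\qquad\|1_I\mathsf E\|_*=o(\ee).
\end{equation}
By \eqref{tails}, the sum $v=\sum v_n$ satisfies $|v|+|v_\sigma|=o(\ub)$ there.

\subsection{Definition of the solution}
Choose $t_0>R_0$ so that $u_0,u_1$ are supported in $|x|<t_0$. Let $w^\circ$ be the transform of the solution to (CP1) which has these data at time $t_0$. It vanishes near $\eta=0$. By \eqref{flux}, $\int((w_\eta^\circ)^2+\mathcal P[w^\circ])\,d\eta dz$ is bounded for $-1/t_0\le\sigma<0$. Let $w$ solve \eqref{eqw} with
\[
 w=w^\circ\quad(\sigma\le\sigma_*),\qquad w|_{\eta=0}=(h+Y)|_{\eta=0}\quad(\sigma\ge\sigma_*),
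\]
and put $\phi=w-h-Y$. The forces $g_n$ are determined by $\phi$ as follows. In stage $n$ let
\[
 \mathsf V=\zeta(z/R)\big(F^0_w(U)-m^2\big).
\]
This is the part of the linearized potential which amplifies errors. It is supported in $\eta\le R$, and satisfies $|\mathsf V|=o(m^2)$ and $|\partial_{\sigma,z}\mathsf V|\le R^C$.

Let $\mathcal M_z,\mathcal M_\sigma,\mathcal M_\eta$ be mollifiers with kernels supported in $|z|\le1/\Omega$, $[1/\Omega,2/\Omega]$ and $[0,\Omega^{-20}]$. Let $\zeta_1(\sigma)$ be supported in $I$, vanish within $2/\Omega$ of $\partial I$, and equal $1$ at distance more than $3/\Omega$. We set
\[
 g_n=\zeta_1\mathcal M_\eta\mathcal M_\sigma\mathcal M_z(1_{I'}\mathsf V\phi),\qquad I'=\{\sigma\in I:\ \|\mathsf V\phi(\sigma)\|_{L^2}\le\Omega\ee\},
\]
with $\phi$ extended by zero to $\eta<0$. This force is always admissible. At time $\sigma$ it uses $\phi$ only up to time $\sigma-1/\Omega$. So $w$ is well defined, step by step, for all $\sigma<0$.

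By Lemma \ref{lem:hflux} and Propositions \ref{prop:U}(c) and \ref{prop:v}, the flux \eqref{coneflux} of $w$ during stage $n$ is
\begin{equation}\label{totalflux}
 1+o(1)\quad(n=n_0),\qquad O(2^{-\delta'n})\quad(n>n_0).
\end{equation}
The first identity in \eqref{flux} therefore gives the scale invariant bound
\begin{equation}\label{apriori}
 \sup_{\sigma\ge\sigma_*}\int w_\eta^2\,d\eta dz+\sup_{\eta\ge0}\int_{\sigma\ge\sigma_*}\mathcal P[w]\,d\sigma dz\lesssim1 .
\end{equation}

\section{Estimates of the error}
We work in the coordinates of stage $n$, with $B=B_n=\ee^{-4}$.

\subsection{Averaging}
\begin{lemma}\label{lem:av}
There is $c=c(d,p)>0$ and a function $\Psi$ on $\{0\le\eta\le10B,\ \sigma\in I\}$, vanishing at $\eta=0$, so that $\tilde W=w-h-\Psi$ and $\mathsf R=\Box\tilde W+F(\tilde W)$ satisfy
\[
 \sup_\sigma\|\Psi\|_{H^1_{\eta,z}}+\|\mathsf R\|_{L^1L^2}\le2^{-cn},\qquad\|\partial\tilde W\|_{L^\infty L^2}+\|\tilde W\|_{\mathcal Y_p}\le B^C .
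\]
\end{lemma}
\begin{proof}
By \eqref{apriori} there is $\sigma_0\in[-4,-2]$ with $\int_{\eta\le10B}\mathcal P[w](\sigma_0)\,d\eta dz\lesssim B$. In the first stage take $\sigma_0=-2$. Let $\mathcal R=\{0\le\eta\le10B,\ \sigma_0\le\sigma\le-2\varsigma\}$. The traces of $W=w-h$ on the two past faces of $\mathcal R$ are bounded by $B^C$ in $H^1\cap L^{p+1}$. Moreover $\Box W+F(W)=\mathsf S(\cdot,\theta(\sigma))$, where
\[
 \mathsf S(\cdot,\theta)=\Delta\mathsf h(\theta)+F(W)-\Lambda|\sigma|^\gamma f(\mathsf h(\theta)+W)
\]
has mean zero in $\theta$. Let $\Psi$ be the retarded solution of $\Box\Psi=1_{\mathcal R}\mathsf S(\cdot,\theta(\sigma))$. Then $\Box\tilde W+F(\tilde W+\Psi)=0$ in $\mathcal R$.

We use a continuity argument in the time $\eta+\sigma$. Truncate $\mathcal R$ at some time, and assume that on the truncated region
\[
 \|\Psi\|_{L^pL^{2p}}\le1,\qquad\|\mathsf R\|_{L^1L^2}\le1 .
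\]
Since $\partial_\sigma G\le CG$, the multiplier $\tilde W_\eta+e^{-C\sigma}\tilde W_\sigma$ bounds the energy of $\tilde W$, and its flux through the future faces, by $B^C$. Extend $\tilde W$ as a free wave minus the retarded solution with source $1_{\mathcal R}F(W)$. The extension also has energy at most $B^C$. By \eqref{bdecay}, $\bar b\in L_z^{2p}$ and $\Delta\mathsf h\in L_z^2$ with norms at most $B^C$. The local theory of Section \ref{sec:local}, used on $B^C$ short intervals, now bounds $\tilde W$ in the Strichartz norms and $\mathsf S$ in $L^1L^2$ by $B^C$. Hence, for a fixed $p'\in(p,p_e)$,
\[
 \|W\|_{H^1(\mathcal R)}+\|W\|_{\mathcal Y_{p'}(\mathcal R)}\le B^C .
\]
Interpolating between $L^2$ and $\mathcal Y_{p'}$, we see that a translation of length $\varrho$ changes $1_{\mathcal R}W$ by at most $B^C\varrho^c$ in $L^pL^{2p}$. So mollification of $1_{\mathcal R}\mathsf S$ in $(\eta,\sigma,z)$ at scale $\varrho$ changes it by at most $B^C\varrho^c$ in $L^1L^2L^\infty_\theta$.

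The mollified source still has mean zero in $\theta$, and $k\doteq\min|\theta'(\sigma)|\gtrsim2^{n(1-\beta)/4}$. Taking a primitive in $\theta$, we write its value at $\theta=\theta(\sigma)$ as $\partial_\sigma S_1+S_2$. Here $S_1,S_2$ and two of their $z$-derivatives are bounded by $B^C\varrho^{-C}/k$ in $L^\infty_{\eta,\sigma}(L^2\cap L^\infty)_z$. Put $\Psi_1=\int_{-\infty}^\eta S_1$. Then $\Psi-\Psi_1$ is a retarded solution whose source is $S_2+\Delta\Psi_1$ plus the mollification error. It vanishes for $\eta\le-1$. The energy, flux and Strichartz estimates give
\[
 \|\Psi\|_{L^pL^{2p}}+\sup_\sigma\|\Psi\|_{H^1_{\eta,z}}\le B^C(\varrho^c+\varrho^{-C}/k).
\]
Take $\varrho$ to be a small negative power of $k$. Since $B=2^{C\delta n}$ and $\delta$ is small, the right side is exponentially small, at a rate independent of $\delta$. The same holds for $\mathsf R=F(\tilde W)-F(\tilde W+\Psi)$. This closes the continuity argument.
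\end{proof}

\subsection{A weighted energy estimate}
Let $B(\sigma)$ increase linearly from $B_n$ to $\lambda B_{n+1}$ on $I$. Put
\[
 \varpi=(1+\eta)^{\alpha-2}\zeta(\eta/B(\sigma)),\qquad\mathcal K_n(\sigma)=\int\varpi\Big(\frac12|\nabla\phi|^2+G(\phi)\Big)d\eta dz .
\]
For large $\eta$ the background loses its shape, and we know nothing about $w$ except \eqref{apriori}. The decay of $\varpi$ makes this harmless. The exponent $\alpha>0$ makes the change of stage a contraction.

\begin{proposition}\label{prop:err}
For all $n\ge n_0$ we have $\mathcal K_n(-2)\le\ee_n^2$ and $\sup_I\mathcal K_n\lesssim\ee_n^2$.
\end{proposition}
\begin{proof}
At the start of stage $n_0$ we have $\phi=w^\circ$ and $\int\mathcal P[w^\circ]\,d\eta dz\lesssim L^{-n_0}$. By \eqref{bdecay} and H\"older's inequality, $\mathcal K_{n_0}(-2)\lesssim B^CL^{-2n_0/(p+1)}=o(\ee^2)$. Now assume $\mathcal K_n(-2)\le\ee^2$. Put $\tilde\phi=\phi-\Psi$ and
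\[
 \mathcal G(s)=G^Y(s)-\tfrac12\mathsf Vs^2,\qquad\mathcal L(\sigma)=\int\varpi\Big(\frac12|\nabla\tilde\phi|^2+\mathcal G(\tilde\phi)\Big).
\]
By Lemmas \ref{lem:G} and \ref{lem:av}, $\mathcal L=(1+o(1))\mathcal K_n+o(\ee^2)$. The function $\tilde\phi$ vanishes at $\eta=0$, and by \eqref{eqY} it solves
\begin{equation}\label{eqphi}
 \Box\tilde\phi+\mathcal G'(\tilde\phi)=(g_n-\mathsf V\tilde\phi)-\mathsf E+\mathsf R .
\end{equation}
Multiplying by $\varpi\tilde\phi_\sigma$ we obtain
\begin{align}
 \mathcal L'+\frac12\int|\varpi_\eta|\tilde\phi_\sigma^2={}&\int\varpi_\sigma\Big(\frac12|\nabla\tilde\phi|^2+\mathcal G\Big)+\int\varpi\,(\partial_\sigma\mathcal G)(\tilde\phi)\nonumber\\
 &+\int\varpi\tilde\phi_\sigma(\mathsf R-\mathsf E)+\int\varpi\tilde\phi_\sigma(g_n-\mathsf V\tilde\phi).\label{identity}
\end{align}
Consider an interval $[-2,\sigma']$ on which $\mathcal L\le4Z^{-2}\ee^2$, and let $\mathcal A^2=\iint|\varpi_\eta|\tilde\phi_\sigma^2$ over this interval. On $\mathcal D=\{0\le\eta\le3R,\ |z|\le4R\}$ we have
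\begin{equation}\label{local}
 \|\tilde\phi(\sigma)\|_{L^2(\mathcal D)}+\|\nabla\tilde\phi(\sigma)\|_{L^2(\mathcal D)}\le R^C\ee .
\end{equation}
In particular $[-2,\sigma']\subset I'$. We estimate the four terms on the right of \eqref{identity}.

\emph{The moving cut-off.} On the support of $\varpi_\sigma$ we have $\eta\simeq B$ and $Y=0$. By \eqref{apriori} and \eqref{bdecay}, the time integral of the first term is $O(B^{\alpha-1})=o(\ee^2)$.

\emph{The potential.} We have $\partial_\sigma\mathcal G=(\partial_\sigma G)^Y+Y_\sigma F^Y-\frac12\mathsf V_\sigma s^2$. With $\zeta=\zeta(z/R)$,
\[
 Y_\sigma=\zeta U_\sigma+o(\ub),\qquad\mathsf V_\sigma=\zeta U_\sigma F^0_{ww}(U)+o(m^2).
\]
Lemma \ref{lem:G} therefore gives
\[
 \partial_\sigma\mathcal G\le(\partial_\sigma\log m_0^2+C\delta+o(1))\mathcal G+\zeta U_\sigma\big(F^Y(s)-\tfrac12F^0_{ww}(U)s^2\big).
\]
The last term is supported in $\mathcal D$ and bounded by $R^C(\Theta^{-1}s^2+|s|^{\min\{3,p+1\}}+|s|^{p+1})$. We know $\|\tilde\phi_\eta\|_{L^2(\mathcal D)}\le R^C$ from \eqref{apriori}. The Sobolev inequality in $(\eta,z)$, in its product form
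\[
 \|\varphi\|_{L^{2d/(d-2)}}\lesssim\|\nabla\varphi\|_{L^2}^{(d-1)/d}\|\varphi_\eta\|_{L^2}^{1/d},
\]
applied to a cut-off of $\tilde\phi$, bounds the integral of $|\tilde\phi|^{2d/(d-2)}$ over the support of $\zeta U$ by $R^C\ee^{2(d-1)/(d-2)}$. We interpolate with \eqref{local} and use $2<p+1<2d/(d-2)$. The integral of the last term is then at most $R^C(\Theta^{-1}\ee^2+\ee^{2+c})=o(\ee^2)$.

\emph{The sources.} By Cauchy--Schwarz and \eqref{eqY}, $\mathsf E$ contributes $o(\ee)\mathcal A$. The part of $Y$ created in stage $j\le n$ has support and derivatives bounded by $B_j^C$ in its own coordinates. After rescaling, its $\sigma$-derivative has norm at most $B_j^C\varsigma^{n-j}$ in $L^2_{\sigma,z}L^\infty_\eta$. Thus $\|\tilde\phi_\sigma\|_{L^\infty L^2}\le B^C$, and $\mathsf R$ contributes $B^C2^{-cn}=o(\ee^2)$.

\emph{The feedback.} We may replace $\phi$ by $\tilde\phi$ in $g_n$, at the cost of $o(\ee)\mathcal A$. Put $g'=\zeta_1\mathcal M_\sigma\mathcal M_z(1_I\mathsf V\tilde\phi)$. The $z$-derivatives of $\mathsf V\tilde\phi$ are controlled by \eqref{local}, and its $\sigma$-derivative by \eqref{local} and $\mathcal A$. Hence
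\[
 \|g'-\mathsf V\tilde\phi\|_{L^2}\le R^C\Omega^{-1/2}(\ee+\mathcal A).
\]
This difference contributes $o(\ee^2+\mathcal A^2)$. Next, $\mathcal M_\eta g'-g'=\partial_\eta g''$, where $g''$ is the convolution of $g'$ in $\eta$ with a bounded kernel supported in $[0,\Omega^{-20}]$. So $g''$ is supported in $\mathcal D$, and for each $\sigma$
\[
 \|g''\|_{L^2}+\|\nabla g''\|_{L^2}+\|g''\|_{L^\infty}\le R^C\Omega^{-1}\ee .
\]
We integrate by parts in $\eta$. By \eqref{eqphi}, $\tilde\phi_{\eta\sigma}-\Delta\tilde\phi$ has $L^1$ norm at most $R^C\ee$ on $[-2,\sigma']\times\mathcal D$. In the term with $\Delta\tilde\phi$ we integrate by parts in $z$. The contribution of $\partial_\eta g''$ is thus at most $R^C\Omega^{-1}\ee(\ee+\mathcal A)=o(\ee^2+\mathcal A^2)$.

These estimates are unchanged by a bounded integrating factor that depends only on $\sigma$. We absorb $\mathcal A^2$ in the left side of \eqref{identity} and obtain
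\[
 \mathcal L(\sigma')\le2^{C\delta}\frac{m_0(\sigma')^2}{m_0(-2)^2}(1+o(1))\ee^2\le2^{C\delta}Z^{-2}(1+o(1))\ee^2 .
\]
By continuity this holds on all of $I$. Finally, the change of stage multiplies the weight by at most $\lambda^{2-\alpha}$ and the integral by $1/L$. Since $\lambda^2/L=Z^2$,
\[
 \mathcal K_{n+1}(-2)\le\lambda^{-\alpha}Z^2\mathcal K_n(-2\varsigma)\le2^{-\alpha+C\delta}(1+o(1))\ee_n^2\le\ee_{n+1}^2 .
\]
The last step holds because $\delta$ was chosen after $\alpha$ and after the exponent of $\ee$.
\end{proof}

\section{Global behaviour of solutions}
We now prove Theorem \ref{main}. The scaling symmetry of (CP1) changes the energy, so we may assume $E_*=1$. By time translation we may use $t_0$ as the initial time.

\subsection{Extension to the whole space}
The function $w$ defines a solution $u$ to (CP1) in $\{|x|\le t,\ t\ge t_0\}$. Its boundary values are supported in $|z|\le1$, where $t\simeq1/|\sigma|$. Define $\kappa>0$ by $\varsigma^{2\kappa}=2^{-\delta'}$; this number depends only on $d$ and $p$. By \eqref{totalflux}, the total energy flux through the cone is $1+o(1)$, and the flux after time $t$ is $O(t^{-2\kappa})$.

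Multiply the boundary values by a cut-off in $\sigma$ which passes from $1$ to $0$ during a stage $j>n_0$. This preserves both flux bounds. Let $u^j$ be the corresponding solution in the cone. It agrees with $u$ before stage $j$ and vanishes on the cone at late times. At such a time we extend its data by zero and solve (CP1) in the whole space. By finite speed of propagation this extends $u^j$.

At time $t_0$ the data of $u^j$ are $(u_0,u_1)$ in $|x|<t_0$. Their energy in $|x|>t_0$ equals the total flux. Their energy in $|x|>\varrho$, for $\varrho>t_0$, is at most the flux after time $\varrho/2$, hence $O(\varrho^{-2\kappa})$. The solutions $u^j$ have uniformly bounded energy and local Strichartz norms. So a subsequence converges weakly, and strongly in $L^2_{\rm loc}$, to a global solution that extends $u$. Its data have the form $(u_0+\tilde u_0,u_1+\tilde u_1)$, with $(\tilde u_0,\tilde u_1)$ supported in $|x|\ge t_0$. By lower semicontinuity $E_\kappa(\tilde u_0,\tilde u_1)<\infty$, and $E(\tilde u_0,\tilde u_1)\le1+o(1)<E^*$ if $n_0$ is large.

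\subsection{Retarded energy}
Fix $n_0$ and let $n\to\infty$. On the slice $\sigma=\sigma_2$ of stage $n$ consider $\Xi=-2\mathcal E\sin\psi_3$. Then $\|\Xi\|_{L^2}^2\to2$. Recall that $h$ is independent of $\eta$. On the support of $\Xi$, the $L^2$ norms of $v$ and $\phi$ are at most $N^{-2}$, by Propositions \ref{prop:v} and \ref{prop:err}. So Proposition \ref{prop:U}(d) gives
\[
 \int w_\eta\,\Xi\,d\eta dz=-\int(U+v+\phi)\,\Xi_\eta\,d\eta dz\longrightarrow2 .
\]
By Cauchy--Schwarz,
\[
 \liminf_{n\to\infty}\ \frac12\int_{\mathrm{supp}\,\Xi}w_\eta^2\,d\eta dz\ge1 .
\]
In the variables $(x,t)$ the support of $\Xi$ is a compact piece of a null hyperplane, on which $t\simeq\varsigma^{-n}$ and $t-|x|\simeq\lambda^n$. The integral above is a lower bound for the energy flux of $u$ through it. Given $\varrho>0$, this piece lies inside the cone $t-|x|>\varrho$ for all large $n$, and energy cannot leave a forward light cone. Therefore
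\[
 \lim_{t\to+\infty}E(t;B(0,t-\varrho))\ge1\qquad\hbox{for every }\varrho>0 .
\]
This means $\Eret(u)\ge1$, and Theorem \ref{main} is proved.

\end{document}
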